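\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ddc}{dd^c}
\newcommand{\map}{\dashrightarrow}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
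\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}

\begin{document}

\title[A decomposition theorem for almost non-negative curvature]{A decomposition theorem for projective manifolds with almost non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex projective manifold which is not uniruled, and which carries a K\"ahler metric of diameter one with Ricci curvature bounded below and almost non-negative scalar curvature, has vanishing first Chern class. A finite \'etale cover therefore splits as in the Beauville-Bogomolov theorem. Moreover, the metric is Gromov-Hausdorff close to the Ricci-flat metric in its class. No lower bound on the volume is assumed. When the Ricci curvature is almost non-negative we also treat uniruled manifolds: up to a finite \'etale cover, the base of the maximal rationally connected fibration is a product of an abelian variety and of possibly singular irreducible Calabi-Yau and symplectic varieties.
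\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

A compact K\"ahler manifold with zero Ricci curvature has a finite \'etale cover which is a product of a complex torus and of simply-connected, irreducible Calabi-Yau and symplectic manifolds (\cite{Bog74,Bea83}). By Yau's theorem \cite{Yau78}, these are exactly the compact K\"ahler manifolds with $c_1(X)=0$ in $H^2(X,\mathbb R)$.

This decomposition survives when the \emph{space} degenerates. Druel and Guenancia \cite{DG18} established it for smoothable klt varieties that are smooth in codimension two, by following Ricci-flat metrics to the singular fiber. It is now known for all projective klt varieties with numerically trivial canonical class (\cite{Dru18,GGK19,HP19}) and for their K\"ahler counterparts (\cite{BGL22}). The factors other than tori are of the following two kinds.

\begin{defn}[{\cite{GKP16}}]
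Let $Y$ be a normal projective variety of dimension at least two, with canonical singularities and $K_Y\sim 0$. Consider the algebra of global reflexive forms on a finite cover of $Y$ which is \'etale in codimension one.
\begin{enumerate}
\item $Y$ is \emph{irreducible Calabi-Yau} if this algebra is always generated by a form of top degree.
\item $Y$ is \emph{irreducible symplectic} if it is always generated by the pull-back of a fixed $2$-form on $Y$ which is non-degenerate on the smooth locus.
\end{enumerate}
\end{defn}

In this paper we ask whether the decomposition survives when the \emph{curvature condition} holds only approximately, with an error that does not depend on the manifold. The exact statement that we perturb is the following: on a compact K\"ahler manifold which is not uniruled, a K\"ahler metric with non-negative scalar curvature is Ricci-flat. This goes back to Yau \cite{Yau74}, once one knows that $K_X$ is pseudoeffective (\cite{BDPP13,Ou25}).

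In Riemannian geometry, nilmanifolds show that an almost Ricci-flat manifold need not carry a Ricci-flat metric. Kapovitch and Lott \cite{KL19} obtained positive results in real dimension four, for almost Ricci-flat metrics and for metrics with almost non-negative scalar curvature, under topological conditions and a lower bound on the volume. The collapsing case is studied in \cite{Lot20}, again in dimension four. In K\"ahler geometry, Chu and Lee \cite{CL21} proved convergence to a Ricci-flat metric for certain non-collapsing sequences with almost non-negative scalar curvature, on a fixed manifold for which $c_1=0$ is assumed.

Our main result holds in every dimension and allows arbitrary collapsing. We write $S_\om^-$ for the negative part of the scalar curvature of a K\"ahler form $\om$, and $\mu_\om$ for its volume measure divided by the total volume.

\begin{thma}
Given a positive integer $n$ and real numbers $\Lambda\ge 1$ and $\delta>0$, there exists $\eps>0$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ which is not uniruled. Suppose that
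\begin{enumerate}
\item[(a)] $X$ is projective, or
\item[(b)] the Todd genus or the $\widehat A$-genus of $X$ is non-zero.
\end{enumerate}
Suppose furthermore that $X$ carries a K\"ahler form $\om$ with
$$\diam(X,\om)\le 1,\qquad \Ric\om\ge-\Lambda\om,\qquad \int_X S_\om^-\,d\mu_\om\le\eps .$$
Then $c_1(X)=0$ in $H^2(X,\mathbb R)$, so that a finite \'etale cover of $X$ is a product of a torus and of irreducible Calabi-Yau and symplectic manifolds. Moreover, the Gromov-Hausdorff distance between $\om$ and the Ricci-flat K\"ahler metric in the class $[\om]$ is at most $\delta$.
\end{thma}

\begin{rem}
In case (a), the class $[\om]$ need not be algebraic. Neither the diameter bound nor the Ricci bound can be dropped, and the integral of $S_\om^-$ cannot be replaced by the integral of $-S_\om$. We refer to Section~\ref{sec:examples} for examples.
\end{rem}

The difficulty in Theorem~A is the following. The Bochner technique shows that a pluricanonical form of bounded degree has almost constant length \emph{on average}. This does not prevent it from vanishing along a divisor of very small volume. Since the metrics may collapse, the complex-analytic theory of non-collapsed limits (see for instance \cite{NC26}) is not available to detect such a divisor. We detect it by deforming the metric instead. The logarithm of the length of the form is inserted in a family of Monge-Amp\`ere equations which preserves a lower Ricci bound. Along this family, closeness of the volume forms gives a bound on the diameter, and a bound on the diameter forces the volume forms to be closer still. A continuity argument then keeps both under control, and this is incompatible with the existence of a zero.

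The outcome is Theorem~\ref{thm:integrability}: under a lower Ricci bound and a diameter bound, a quasi-plurisubharmonic function that is close to a constant in $L^1$ has very mild singularities. On a fixed K\"ahler manifold this follows from the semicontinuity theorem of Demailly and Koll\'ar \cite{DK01}; the point is that it holds uniformly. Monge-Amp\`ere equations of the same shape were used by Demailly, Peternell and Schneider \cite{DPS93} to produce metrics with a lower Ricci bound and to control the diameter of sets of large measure. For diameter bounds and metric stability relative to a fixed background metric, see \cite{FGS20,GSS26}. Here the background itself varies and may collapse.

Almost non-negative scalar curvature says little about a uniruled manifold. Almost non-negative \emph{Ricci} curvature says much more, and this is where the singular decomposition theorem enters.

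\begin{thmb}
For every positive integer $n$ there exists $\eps>0$ with the following property. Let $X$ be a projective manifold of dimension $n$ carrying a K\"ahler form $\om$ with
$$\diam(X,\om)\le1,\qquad \Ric\om\ge-\eps\om .$$
Then there exist a finite \'etale cover $X'\to X$ and a dominant, almost holomorphic map
$$f'\colon X'\map A\times\prod_{i\in I}Y_i\times\prod_{j\in J}Z_j$$
such that the following holds.
\begin{enumerate}
\item The general fiber of $f'$ is rationally connected.
\item $A$ is an abelian variety, the $Y_i$ are irreducible Calabi-Yau varieties and the $Z_j$ are irreducible symplectic varieties, all with terminal singularities.
\item No prime divisor on $X'$ is mapped by $f'$ into a subset of codimension at least two.
\end{enumerate}
\end{thmb}

The target is allowed to be a point. Theorem~B is an analogue of the theorem of Zhang \cite{Zha05} on manifolds with nef anticanonical bundle, and we follow his idea of using the positivity of relative canonical classes.

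Applying Theorem~A with $\Lambda=1$ gives the following statement.

\begin{corc}
Let $(X_i,\om_i)$ be a sequence of projective manifolds of a fixed dimension, endowed with K\"ahler forms such that $\Ric\om_i\ge-\om_i$. Suppose that the sequence converges to a point in the Gromov-Hausdorff sense. Then, for all large $i$, either $X_i$ is uniruled or $c_1(X_i)=0$. In particular, $\kappa(X_i)\le 0$.
\end{corc}

\begin{rem}
Case (a) of Theorem~A, Theorem~B and Corollary~C use the existence of good minimal models and the effective Iitaka fibration theorem. These were obtained recently in the preprints \cite{OAI1,OAI2} (see also \cite{LA26,UI26}), and are recalled as Theorem~\ref{thm:mmp}. Sections~\ref{sec:comparison} and~\ref{sec:integrability} and case (b) of Theorem~A do not depend on them.
\end{rem}

Our results stop short of a complete picture in two respects. First, Theorem~A leaves out the non-projective manifolds for which (b) fails; see Remark~\ref{rem:kahler} for what is missing. Second, when $-K_X$ is nef, Cao and H\"oring \cite{CH19} prove that the fibration is a locally trivial morphism onto a smooth base, and we do not know whether this holds in the setting of Theorem~B. We also do not settle the following statement, since we cannot exclude uniruled manifolds.

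\begin{conj}
There exists $\eps(n)>0$ such that a compact K\"ahler manifold $(X,\om)$ of dimension $n$ with $|\Ric\om|\cdot\diam(X,\om)^2\le\eps(n)$ has vanishing first Chern class.
\end{conj}

\subsection*{Structure of the paper}
Section~\ref{sec:notation} fixes the notation and states the known results that we use. In Section~\ref{sec:comparison}, we compare two cohomologous K\"ahler metrics whose volume forms are close. Section~\ref{sec:integrability} contains the continuity argument described above. Theorems~A and~B are proved in Sections~\ref{sec:A} and~\ref{sec:B}. The examples of Section~\ref{sec:examples} explain the role of each assumption.

\section{Notation, conventions, and known results}\label{sec:notation}

\subsection{Global conventions}
All manifolds are connected, and all varieties are defined over $\mathbb C$. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties which is \'etale in codimension one. For a real number $a$, we write $a_+=\max(a,0)$.

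We set $\ddc=i\partial\bar\partial$. If $g$ is a local equation of an effective divisor $N$, then $\ddc\log|g|^2=2\pi[N]$. Let $\om$ be a K\"ahler form on a compact manifold $X$ of dimension $n$. We write
$$\mu_\om=\frac{\om^n}{\int_X\om^n},\qquad \Delta_\om=\tr_\om\ddc,\qquad \Ric\om=-\ddc\log\om^n,\qquad S_\om=\tr_\om\Ric\om .$$
Thus $-\Ric\om$ represents $2\pi c_1(K_X)$, and $\Delta_\om$ and $S_\om$ are one half of their Riemannian counterparts. Given a smooth closed real $(1,1)$-form $\theta$, a function $u\not\equiv-\infty$ is \emph{$\theta$-psh} if it is quasi-plurisubharmonic and $\theta+\ddc u\ge0$. In that case $(\Delta_\om u)\mu_\om$ is a signed measure of total mass zero, and we denote its total variation by $\|\Delta_\om u\|$. It is twice the mass of the negative part.

\begin{notation}
We denote by $\sK(n,\Lambda,D)$ the class of compact K\"ahler manifolds $(X,\om)$ of dimension $n$ with $\Ric\om\ge-\Lambda\om$ and $\diam(X,\om)\le D$.
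\end{notation}

\subsection{Lower Ricci bounds}
The three facts below involve only the normalized measure. None of them requires a lower bound on the volume.

\begin{fact}[Bishop-Gromov]\label{fact:BG}
If $\Ric\om\ge-\Lambda\om$ and $0<r\le R$, then $\mu_\om(B(x,r))\ge c\,\mu_\om(B(x,R))$ for every $x\in X$, where $c>0$ depends only on $n,\Lambda,r$ and $R$.
\end{fact}

\begin{fact}[Segment inequality, {\cite[Theorem 2.11]{CC96}}]\label{fact:segment}
Let $(X,\om)\in\sK(n,\Lambda,D)$, and let $h\ge0$ be continuous. Denote by $\gamma_{xy}$ the minimizing geodesic from $x$ to $y$, which is unique for almost every pair $(x,y)$. Then
$$\int_{X\times X}\Big(\int_{\gamma_{xy}}h\,ds\Big)\,d\mu_\om(x)\,d\mu_\om(y)\le C(n,\Lambda,D)\int_Xh\,d\mu_\om .$$
\end{fact}

\begin{fact}\label{fact:heat}
Let $(X,\om)\in\sK(n,\Lambda,D)$, and let $p_t$ be the kernel of $e^{t\Delta_\om}$ with respect to $\mu_\om$. Then
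$$|p_t(x,y)-1|\le Ct^{-n}e^{-ct}\qquad\text{for all }t>0,$$
where $C,c>0$ depend only on $n,\Lambda$ and $D$. For $t\le 1$ this is the heat kernel bound of \cite{LY86} combined with volume comparison. For $t\ge 1$ it then follows from the eigenfunction expansion and the lower bound for the first eigenvalue in \cite{LY80}.
\end{fact}

We will use the heat kernel only through the next lemma.

\begin{lemma}\label{lemma:mean}
Let $(X,\om)\in\sK(n,\Lambda,D)$, and let $u$ be a quasi-plurisubharmonic function with $\Delta_\om u\ge-a$ for some $a\ge0$. Then, for all $0<t\le1$,
$$\int_X(\sup u-u)\,d\mu_\om\le at+Ct^{-n}\|\Delta_\om u\|,$$
where $C$ depends only on $n,\Lambda$ and $D$. In particular, the left-hand side is at most $(1+2C)a$.
\end{lemma}

\begin{proof}
Set $u_s=e^{s\Delta_\om}u$. Then $\partial_su_s=e^{s\Delta_\om}\Delta_\om u\ge-a$, and $u_s\to u$ in $L^1$ as $s\to0$. Hence $u\le u_t+at$ almost everywhere. The supremum of a quasi-plurisubharmonic function is its essential supremum, so $\sup u\le\sup u_t+at$. Since $(\Delta_\om u)\mu_\om$ has total mass zero, Fact~\ref{fact:heat} gives $|\partial_su_s|\le Cs^{-n}e^{-cs}\|\Delta_\om u\|$. As $s\to\infty$, the function $u_s$ tends to $\int_Xu\,d\mu_\om$. Integrating from $t$ to $\infty$ proves the inequality. For the last assertion, take $t=1$ and note that $\|\Delta_\om u\|\le2a$.
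\end{proof}

\subsection{Pluripotential theory}
The following statements concern a fixed compact K\"ahler manifold $(X,\om)$. No uniformity is claimed or needed.

\begin{fact}\label{fact:ppt}\leavevmode
\begin{enumerate}
\item Every $\om$-psh function is a decreasing limit of smooth $\om$-psh functions (\cite{Dem92,BK07}).
\item For $\lambda>0$ and $h\in C^\infty(X,\mathbb R)$, there is a unique smooth function $\phi$ such that $\om+\ddc\phi>0$ and $(\om+\ddc\phi)^n=e^{\lambda\phi+h}\om^n$ (\cite{Aub78,Yau78}).
\item There are $\alpha,C>0$ such that $\int_Xe^{-\alpha(\phi-\sup\phi)}d\mu_\om\le C$ for all $\om$-psh functions $\phi$ (\cite{Tia87}).
\item Let $\phi_j\le0$ be smooth $\om$-psh functions converging in $L^1$ to an $\om$-psh function $\phi$. If the numbers $\int_X(-\phi_j)(\om+\ddc\phi_j)^n$ are bounded, then $\phi$ has finite energy, and all its Lelong numbers vanish (\cite{GZ07}). Consequently $e^{-b\phi}$ is integrable for every $b>0$ (\cite{Sko72}).
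\end{enumerate}
\end{fact}

\subsection{Positivity of canonical bundles}

\begin{thm}\label{thm:psef}
Let $X$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item $X$ is not uniruled if and only if $K_X$ is pseudoeffective \textup{(\cite{BDPP13,Ou25})}.
\item If $K_X$ is pseudoeffective, then so is the determinant of any torsion-free quotient of $\Omega_X^p$ \textup{(\cite{CP19,Ou25,CP25})}.
\item Let $L$ be a line bundle with a singular Hermitian metric whose curvature current is positive and whose multiplier ideal is trivial. Then there is a surjection $H^0(X,\Omega_X^{n-q}\otimes L)\to H^q(X,K_X\otimes L)$ for every $q$ \textup{(\cite[Theorem 0.1]{DPS01})}.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Pau17}}]\label{thm:paun}
Let $g\colon W\to Z$ be a surjective holomorphic map with connected fibers between compact K\"ahler manifolds, and let $\beta$ be a smooth, closed, semipositive $(1,1)$-form on $W$. Suppose that $2\pi c_1(K_{W_z})+[\beta]_{|W_z}$ is a K\"ahler class for all $z$ in a dense Zariski open set of regular values. Then $2\pi c_1(K_{W/Z})+[\beta]$ is pseudoeffective.
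\end{thm}

\subsection{Minimal models}

\begin{thm}\label{thm:mmp}
For every $n$ there is a positive integer $m_n$ with the following property. Let $Z$ be a projective manifold of dimension at most $n$ with $K_Z$ pseudoeffective.
\begin{enumerate}
\item $Z$ is birational to a $\mathbb Q$-factorial terminal projective variety with semiample canonical divisor \textup{(\cite[Theorem 11.1]{OAI1}; see also \cite{LA26})}.
\item The linear system $|m_nK_Z|$ is non-empty and defines the Iitaka fibration of $Z$ \textup{(\cite[Theorem 1.1]{OAI2}; see also \cite[Theorem 1.1]{UI26})}.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.5]{HP19}}]\label{thm:BB}
A normal projective variety with klt singularities and numerically trivial canonical class has a quasi-\'etale cover which is a product of an abelian variety and of irreducible Calabi-Yau and irreducible symplectic varieties.
\end{thm}

\section{Comparison of cohomologous K\"ahler metrics}\label{sec:comparison}

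By Calabi's uniqueness theorem, a K\"ahler metric is determined by its class and its volume form. In this section we show that, under lower Ricci bounds, this is stable in the Gromov-Hausdorff sense. For two cohomologous K\"ahler forms $\om$ and $\om'$ on $X$, set
$$\tau(\om,\om')=\sup_{E}|\mu_\om(E)-\mu_{\om'}(E)|=\int_X\Big(1-\frac{\om'^n}{\om^n}\Big)_+d\mu_\om=\int_X\Big(\frac{\om'^n}{\om^n}-1\Big)_+d\mu_\om ,$$
where $E$ runs over the Borel subsets of $X$.

\begin{prop}\label{prop:comparison}
Given $n$, $\Lambda$ and $\delta>0$, there exists $\tau_0>0$ with the following property. Let $(X,\om)\in\sK(n,\Lambda,1)$, and let $\om'\in[\om]$ be a K\"ahler form with $\Ric\om'\ge-\Lambda\om'$ and $\tau(\om,\om')\le\tau_0$. Then
\begin{enumerate}
\item $\diam(X,\om')\le6$, and
\item the Gromov-Hausdorff distance between $(X,\om)$ and $(X,\om')$ is at most $\delta$.
\end{enumerate}
\end{prop}

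It will be essential that no bound on the diameter of $\om'$ is assumed. We start with an estimate that does not involve curvature.

\begin{lemma}\label{lemma:amgm}
Let $\om$ and $\om'$ be cohomologous K\"ahler forms, set $\tau=\tau(\om,\om')$, and let $b$ be the largest eigenvalue of $\om'$ with respect to $\om$. Then
$$\int_X(\sqrt b-1)_+\,d\mu_\om\le\tau+\sqrt{n\tau}.$$
\end{lemma}

\begin{proof}
Let $a$ be the smallest eigenvalue, and let $A$ and $G$ be the arithmetic and geometric means of the eigenvalues. Since the two forms are cohomologous, $\int_XA\,d\mu_\om=1$. Since $G^n=\om'^n/\om^n$ and $G\ge\min(1,G^n)$, we have $\int_XG\,d\mu_\om\ge1-\tau$. Therefore
$$\int_X(A-G)\,d\mu_\om\le\tau .$$
Replacing both $a$ and $b$ by $\sqrt{ab}$ preserves the product of the eigenvalues and lowers their sum by $(\sqrt b-\sqrt a)^2$. The inequality of the means, applied to the new list, gives $(\sqrt b-\sqrt a)^2\le n(A-G)$. As $a\le G$, we obtain
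$$(\sqrt b-1)_+\le(\sqrt G-1)_++\sqrt{n(A-G)}\le(G^n-1)_++\sqrt{n(A-G)}.$$
The lemma follows by integration and the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Write $\tau=\tau(\om,\om')$. Let $d$, $B$, $\mu$ denote the distance, the open balls and the normalized measure of $\om$, and let $d'$, $B'$, $\mu'$ denote those of $\om'$. The constants $C$ and $c$ below depend only on $n$ and $\Lambda$.

Measuring an $\om$-geodesic with $\om'$ gives
$d'(x,y)\le d(x,y)+\int_{\gamma_{xy}}(\sqrt b-1)_+\,ds$.
By Fact~\ref{fact:segment} and Lemma~\ref{lemma:amgm},
\begin{equation}\label{eq:onesided}
\int_{X\times X}(d'-d)_+\,d\mu\,d\mu\le C\sqrt\tau .
\end{equation}
Choose $x$ such that $\int_X(d'-d)_+(x,y)\,d\mu(y)\le C\sqrt\tau$. Since $d\le1$, the complement of $B'(x,2)$ has $\mu$-measure at most $C\sqrt\tau$, and hence
$$\mu'\big(X\smallsetminus B'(x,2)\big)\le C\sqrt\tau+\tau .$$
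Suppose that some point $z$ satisfies $d'(x,z)=3$. Then $B'(z,1)$ is disjoint from $B'(x,2)$, while $B'(z,5)$ contains it. Fact~\ref{fact:BG}, applied to $\om'$, yields
$$C\sqrt\tau+\tau\ge\mu'\big(B'(z,1)\big)\ge c\,\mu'\big(B'(z,5)\big)\ge c\,(1-C\sqrt\tau-\tau).$$
This is impossible if $\tau_0$ is small. As $X$ is connected, it follows that $X=B'(x,3)$, which proves (1).

We now know that $(X,\om')\in\sK(n,\Lambda,6)$, so \eqref{eq:onesided} also holds with the roles of $\om$ and $\om'$ exchanged. The function $(d-d')_+$ takes values in $[0,1]$, so its integrals against $\mu\otimes\mu$ and $\mu'\otimes\mu'$ differ by at most $2\tau$. Hence
\begin{equation}\label{eq:twosided}
\int_{X\times X}|d'-d|\,d\mu\,d\mu\le C\sqrt\tau .
\end{equation}
Set $r=\delta/4$. By Fact~\ref{fact:BG}, there is $v=v(n,\Lambda,r)>0$ such that $\mu(B(x,r))\ge v$ and $\mu'(B'(x,r))\ge v$ for all $x$. Put
$$E(x)=\{y\in X \,:\, |d'(x,y)-d(x,y)|>r\}\qquad\text{and}\qquad U=\{x\in X \,:\, \mu(E(x))<v/2\}.$$
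By \eqref{eq:twosided}, we have $\mu(X\smallsetminus U)\le2C\sqrt\tau/(rv)$. If $\tau_0$ is small, both $\mu(X\smallsetminus U)$ and $\mu'(X\smallsetminus U)$ are less than $v$. Thus $U$ is $r$-dense for both distances.

Given $x,y\in U$, we can pick a point $z\in B(y,r)$ outside $E(x)\cup E(y)$. Then $d'(y,z)\le2r$, and
$$|d'(x,y)-d(x,y)|\le d'(y,z)+|d'(x,z)-d(x,z)|+d(y,z)\le4r .$$
The Gromov-Hausdorff distance between $(U,d)$ and $(U,d')$ is therefore at most $2r$. The distance between $(X,d)$ and $(X,d')$ is then at most $4r=\delta$, which proves (2).
\end{proof}

\section{Singularities of almost constant potentials}\label{sec:integrability}

This section contains the main analytic result of the paper.

\begin{thm}\label{thm:integrability}
Given $n$, $\Lambda\ge1$ and $k\ge1$, there exists $\eta>0$ with the following property. Let $(X,\om)\in\sK(n,\Lambda,1)$, and let $u$ be a $\Lambda\om$-psh function with
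$$\int_X(\sup u-u)\,d\mu_\om\le\eta .$$
Then $e^{-ku}$ is integrable.
\end{thm}

\subsection{The continuity argument}
We fix $n$, $\Lambda$ and $k$, and we set $\lambda=(2k+1)\Lambda$. We first prove an a priori estimate for smooth potentials.

\begin{prop}\label{prop:apriori}
There exist $\eta>0$ and $C_0>0$, depending only on $n$, $\Lambda$ and $k$, with the following property. Let $(X,\om)\in\sK(n,\Lambda,1)$, and let $v\le0$ be a smooth $\Lambda\om$-psh function with $\int_X|v|\,d\mu_\om\le2\eta$. Let $\om'=\om+\ddc\phi$ be the K\"ahler form that solves
$$\om'^n=e^{F}\om^n,\qquad F=\lambda\phi-2kv .$$
Then
$$\phi\le0,\qquad\int_Xe^{\lambda\phi}\,d\mu_\om\ge\frac12,\qquad\int_XF_+\,d\mu_{\om'}\le C_0 .$$
\end{prop}

\begin{proof}
We first choose the constants. Let $\tau_0\le1/2$ be given by Proposition~\ref{prop:comparison} for the dimension $n$, the Ricci bound $\lambda$, and $\delta=1$. By Lemma~\ref{lemma:mean}, there is $C_0>0$ such that
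\begin{equation}\label{eq:green}
\int_X(H-\inf H)\,d\mu_{\om'}\le C_0
\end{equation}
whenever $(X,\om')\in\sK(n,\lambda,6)$ and $H$ is a smooth function with $\Delta_{\om'}H\le n\lambda$. Finally, set
$$L=\frac{4C_0}{\tau_0}\qquad\text{and}\qquad\eta=\frac{\tau_0\,e^{-L}}{16k}.$$

For $t\in[0,1]$, use Fact~\ref{fact:ppt}(2) to find the K\"ahler form $\om_t=\om+\ddc\phi_t$ with
$$\om_t^n=e^{F_t}\om^n,\qquad F_t=\lambda\phi_t-2ktv .$$
We have $\phi_0=0$ and $\phi_1=\phi$. At a maximum point of $\phi_t$ we have $F_t\le0$, so $\phi_t\le0$ on $X$. Applied to $\phi_t-\phi_s$, the maximum principle gives $\lambda\sup|\phi_t-\phi_s|\le2k|t-s|\sup|v|$. Hence the function
$$\theta(t)=\int_X(1-e^{\lambda\phi_t})\,d\mu_\om$$
is continuous, and $\theta(0)=0$. Since $F_t\ge\lambda\phi_t$ and $\phi_t\le0$, we also have
\begin{equation}\label{eq:tau}
\tau(\om,\om_t)\le\theta(t).
\end{equation}
Next, $\ddc v\ge-\Lambda\om$ and the choice of $\lambda$ give
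$$\ddc F_t=\lambda\om_t-\lambda\om-2kt\,\ddc v\le\lambda\om_t-\Lambda\om .$$
This has two consequences:
\begin{equation}\label{eq:two}
\Ric\om_t=\Ric\om-\ddc F_t\ge-\lambda\om_t\qquad\text{and}\qquad\Delta_{\om_t}F_t\le n\lambda .
\end{equation}

We claim that
\begin{equation}\label{eq:bootstrap}
\theta(t)\le\tau_0\quad\Longrightarrow\quad\int_X(F_t)_+\,d\mu_{\om_t}\le C_0\quad\text{and}\quad\theta(t)\le\tau_0/2 .
\end{equation}
Indeed, suppose that $\theta(t)\le\tau_0$. By \eqref{eq:tau}, \eqref{eq:two} and Proposition~\ref{prop:comparison}, we have $(X,\om_t)\in\sK(n,\lambda,6)$. So \eqref{eq:green} applies to $\om_t$ and $F_t$. The forms $\om$ and $\om_t$ have the same volume, so $\inf F_t\le0$, and therefore $(F_t)_+\le F_t-\inf F_t$. This proves the first conclusion.

For the second one, note that $e^{\lambda\phi_t}\mu_\om=e^{2ktv}\mu_{\om_t}$. Thus
$$\theta(t)=\int_X(1-e^{2ktv})\,d\mu_{\om_t}.$$
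The integrand lies between $0$ and $\min(1,2k|v|)$. On the set $\{F_t\le L\}$ we have $\mu_{\om_t}\le e^L\mu_\om$, and the complement of this set has $\mu_{\om_t}$-measure at most $C_0/L$. Hence
$$\theta(t)\le\frac{C_0}{L}+2ke^L\int_X|v|\,d\mu_\om\le\frac{\tau_0}4+4ke^L\eta=\frac{\tau_0}2 ,$$
and the claim follows.

By \eqref{eq:bootstrap}, the continuous function $\theta$ takes no value in $(\tau_0/2,\tau_0]$. Since $\theta(0)=0$, we get $\theta(1)\le\tau_0/2\le1/2$. Applying \eqref{eq:bootstrap} at $t=1$ completes the proof of the proposition.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:integrability}]
Let $\eta$ be as in Proposition~\ref{prop:apriori}. From now on $(X,\om)$ is fixed, and constants may depend on it. We may assume that $\sup u=0$. By Fact~\ref{fact:ppt}(1), there are smooth $\Lambda\om$-psh functions $u_j$ decreasing to $u$. Then $\sup u_j\to0$, so the functions $v_j=u_j-\sup u_j\le 0$ converge to $u$ pointwise and in $L^1$. For large $j$, Proposition~\ref{prop:apriori} applies to $v_j$. Let $\phi_j$, $F_j$ and $\om_j=\om+\ddc\phi_j$ be the resulting data.

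The proposition gives $-\lambda^{-1}\log2\le\sup\phi_j\le0$. Passing to a subsequence, we may assume that $\phi_j$ converges in $L^1$ and almost everywhere to an $\om$-psh function $\phi$. Let $\alpha$ be as in Fact~\ref{fact:ppt}(3). Jensen's inequality for the measure $\mu_{\om_j}=e^{F_j}\mu_\om$ gives
$$\int_X(-\alpha\phi_j-F_j)\,d\mu_{\om_j}\le\log\int_Xe^{-\alpha\phi_j}\,d\mu_\om .$$
The right-hand side is bounded, and $\int_XF_j\,d\mu_{\om_j}\le C_0$. Thus the numbers $\int_X(-\phi_j)\,\om_j^n$ are bounded. By Fact~\ref{fact:ppt}(4), the function $e^{-\lambda\phi}$ is integrable.

On the other hand, $\int_Xe^{\lambda\phi_j-2kv_j}d\mu_\om=1$ for every $j$, so Fatou's lemma gives $\int_Xe^{\lambda\phi-2ku}d\mu_\om\le1$. By the Cauchy-Schwarz inequality,
$$\int_Xe^{-ku}\,d\mu_\om\le\Big(\int_Xe^{\lambda\phi-2ku}\,d\mu_\om\Big)^{1/2}\Big(\int_Xe^{-\lambda\phi}\,d\mu_\om\Big)^{1/2}<\infty .$$
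This proves the theorem.
\end{proof}

We will apply the theorem in the following form.

\begin{cor}\label{cor:nopole}
Given $n$, $\Lambda\ge1$ and $k\ge1$, there exists $\eta'>0$ with the following property. Let $(X,\om)\in\sK(n,\Lambda,1)$, and let $u$ be a $\Lambda\om$-psh function with $\|\Delta_\om u\|\le\eta'$. Then, for every integer $m$ with $1\le m\le k$, the following holds.
\begin{enumerate}
\item The function $e^{-mu}$ is integrable.
\item Let $N$ be an effective integral divisor such that $\chi+\ddc u\ge\frac{2\pi}{m}[N]$ for some smooth closed real $(1,1)$-form $\chi$. Then $N=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\eta\le 1$ be given by Theorem~\ref{thm:integrability}. Apply Lemma~\ref{lemma:mean} with $a=n\Lambda$ and $t=\eta/(2n\Lambda)$. For $\eta'$ small enough, we get $\int_X(\sup u-u)\,d\mu_\om\le\eta$. Since $u$ is bounded above, (1) follows.

In the situation of (2), let $g$ be a local equation of $N$. Then $mu-\log|g|^2$ agrees almost everywhere with a quasi-plurisubharmonic function, so it is locally bounded above. By (1), the function $|g|^{-2}$ is locally integrable. Hence $g$ has no zero.
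\end{proof}

\section{Proof of Theorem A}\label{sec:A}

We first record what Corollary~\ref{cor:nopole} says about an arbitrary compact K\"ahler manifold with almost non-negative scalar curvature.

\begin{prop}\label{prop:canonical}
Given $n$, $\Lambda\ge1$ and $k\ge1$, there exists $\eps>0$ with the following property. Let $(X,\om)\in\sK(n,\Lambda,1)$ satisfy $\int_XS_\om^-\,d\mu_\om\le\eps$, and let $m$ be an integer with $1\le m\le k$.
\begin{enumerate}
\item If $K_X$ is pseudoeffective, then $K_X^{\otimes m}$ has a singular Hermitian metric with positive curvature current and trivial multiplier ideal.
\item If $N$ is an effective integral divisor such that $mK_X-N$ is pseudoeffective, then $N=0$.
\end{enumerate}
In particular, a non-zero section of $K_X^{\otimes m}$ vanishes nowhere.
\end{prop}

\begin{proof}
Set $\eps=\eta'/2$, with $\eta'$ as in Corollary~\ref{cor:nopole}. Let $T$ be any closed positive current in the class $2\pi c_1(K_X)$, and write $T=-\Ric\om+\ddc u$. Then $\ddc u\ge\Ric\om$. So $u$ is $\Lambda\om$-psh and $\Delta_\om u\ge S_\om$, and consequently
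\begin{equation}\label{eq:laplacian}
\|\Delta_\om u\|\le2\int_XS_\om^-\,d\mu_\om\le\eta' .
\end{equation}
Thus Corollary~\ref{cor:nopole} applies to $u$.

Let $h$ be the metric on $K_X$ induced by $\om$. The metric $h^{\otimes m}e^{-mu}$ has curvature $mT$, and its multiplier ideal is trivial by Corollary~\ref{cor:nopole}(1). This proves (1). In the situation of (2), we can choose $T$ with $T\ge\frac{2\pi}m[N]$, and Corollary~\ref{cor:nopole}(2) gives $N=0$. The last assertion is the case where $N$ is the divisor of a section.
\end{proof}

Case (b) of Theorem~A rests on the next lemma. Its proof adapts an argument of Demailly, Peternell and Schneider \cite{DPS01}, keeping track of the degrees.

\begin{lemma}\label{lemma:genus}
Set $M=(n+1)(2^n+1)$ and $k_n=2^n(M+1)$. Let $X$ be a compact K\"ahler manifold of dimension $n$ with $K_X$ pseudoeffective, whose Todd genus or $\widehat A$-genus is non-zero. Suppose that assertions \textup{(1)} and \textup{(2)} of Proposition~\ref{prop:canonical} hold for all $m\le k_n$. Then $K_X$ is torsion.
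\end{lemma}

\begin{proof}
Consider the polynomial $P(t)=\int_Xe^{tc_1(K_X)}\,\mathrm{td}(X)$, which has degree at most $n$. The Todd genus is $P(0)$ and the $\widehat A$-genus is $P(1/2)$, so $P\neq0$. By Riemann-Roch, $\chi(X,K_X^{\otimes(j+1)})\neq0$ for all but at most $n$ values of $j\in\{1,\dots,M\}$. For each such $j$, Theorem~\ref{thm:psef}(3) provides an integer $p\in\{0,\dots,n\}$ and a non-zero section
$$s_j\in H^0\big(X,\Omega_X^p\otimes K_X^{\otimes j}\big).$$
There are at least $(n+1)2^n+1$ such values of $j$, so one value of $p$ occurs more than $2^n$ times. We fix this $p$.

The bundle $\Omega_X^p$ has rank at most $2^n$. Hence the corresponding sections $s_j$ are linearly dependent at a general point, after locally trivializing $K_X$. Let $(s_j)_{j\in I}$ be a minimal subfamily with this property, so that $2\le|I|\le2^n+1$. Let $\sG\subset\Omega_X^p$ be the saturation of the image of $\bigoplus_{j\in I}K_X^{\otimes(-j)}$. It has rank $|I|-1$. For $a\in I$, set $l_a=\sum_{j\in I\smallsetminus\{a\}}j$. By minimality, $\bigwedge_{j\neq a}s_j$ is a non-zero section of $\det\sG\otimes K_X^{\otimes l_a}$. Denote its divisor by $N_a$.

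Write $\det\Omega_X^p=K_X^{\otimes e}$, where $0\le e\le2^n$. We have
$$K_X^{\otimes(l_a+e)}\otimes\sO_X(-N_a)\cong K_X^{\otimes e}\otimes(\det\sG)^{-1}\cong\det(\Omega_X^p/\sG).$$
This line bundle is trivial if $\sG=\Omega_X^p$, and it is pseudoeffective by Theorem~\ref{thm:psef}(2) otherwise. Since $1\le l_a+e\le k_n$, we conclude that $N_a=0$. Hence $K_X^{\otimes l_a}\cong(\det\sG)^{-1}$ for every $a\in I$. For distinct $a,b\in I$ we have $l_a-l_b=b-a$, so $K_X^{\otimes(b-a)}\cong\sO_X$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem A]
Let $\eps$ be given by Proposition~\ref{prop:canonical} for $k=\max(m_n,k_n)$, where $m_n$ and $k_n$ are as in Theorem~\ref{thm:mmp} and Lemma~\ref{lemma:genus}. By Theorem~\ref{thm:psef}(1), $K_X$ is pseudoeffective.

In case (a), Theorem~\ref{thm:mmp}(2) gives a non-zero section of $K_X^{\otimes m_n}$, and this section vanishes nowhere by Proposition~\ref{prop:canonical}. In case (b), we apply Lemma~\ref{lemma:genus}. In either case $K_X$ is torsion. So $c_1(X)=0$, and the decomposition follows from \cite{Bea83}.

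It remains to compare the metrics. Write $\Ric\om=\ddc u$, with $u$ smooth and $\int_Xe^u\,d\mu_\om=1$. The Ricci-flat K\"ahler form $\om'\in[\om]$ satisfies $\om'^n=e^u\om^n$. Since $\sup u\ge0$,
$$\tau(\om,\om')=\int_X(1-e^u)_+\,d\mu_\om\le\int_X(-u)_+\,d\mu_\om\le\int_X(\sup u-u)\,d\mu_\om .$$
As in \eqref{eq:laplacian}, we have $\|\Delta_\om u\|\le2\eps$. Lemma~\ref{lemma:mean} then gives $\tau(\om,\om')\le n\Lambda t+2Ct^{-n}\eps$ for all $0<t\le1$. Choosing first $t$ and then $\eps$ small enough in terms of $n$, $\Lambda$ and $\delta$, we conclude by Proposition~\ref{prop:comparison}(2).
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $D_i$ be the diameter of $(X_i,\om_i)$, so that $D_i\to0$. The form $D_i^{-2}\om_i$ has diameter one, Ricci curvature at least $-D_i^2$, and scalar curvature at least $-nD_i^2$. For large $i$, Theorem~A applies to it unless $X_i$ is uniruled.
\end{proof}

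\begin{rem}\label{rem:kahler}
Projectivity was used only to produce one pluricanonical form of bounded degree. Given $m$, the conclusions of Theorem~A hold for every compact K\"ahler manifold with $h^0(X,K_X^{\otimes m})\neq0$, with $\eps$ depending also on $m$. A K\"ahler version of the non-emptiness statement in Theorem~\ref{thm:mmp}(2) would therefore make assumptions (a) and (b) unnecessary.
\end{rem}

\section{Proof of Theorem B}\label{sec:B}

Throughout this section, $m=m_n$ is the integer of Theorem~\ref{thm:mmp}, and $\eta'$ is given by Corollary~\ref{cor:nopole} for $\Lambda=1$ and $k=m$. We set
$$\eps=\min\Big(\frac12,\frac{\eta'}{4n}\Big),$$
and we let $(X,\om)$ be as in Theorem~B.

Let $f\colon X\map Z$ be the maximal rationally connected fibration of $X$, where $Z$ is any smooth projective model of the base. The map $f$ is almost holomorphic: it restricts to a proper morphism $X^\circ\to Z^\circ$ between dense open subsets (\cite[Chapter IV.5]{Kol96}). If $Z$ is a point, there is nothing to prove, so we assume that $\dim Z>0$. Then $Z$ is not uniruled by \cite{GHS03}, and $K_Z$ is pseudoeffective. Choose a smooth projective resolution $W$ of the graph of $f$, with projections
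$$\nu\colon W\to X\qquad\text{and}\qquad g\colon W\to Z,$$
such that $\nu$ is an isomorphism over $X^\circ$. By properness, $g^{-1}(Z^\circ)=\nu^{-1}(X^\circ)$.

\subsection{Pluricanonical divisors on the base}

\begin{lemma}\label{lemma:base}
For every divisor $B\in|mK_Z|$, we have $\nu_*g^*B=0$.
\end{lemma}

\begin{proof}
Set $N=\nu_*g^*B$, and consider the smooth semipositive form $\beta=\nu^*(\Ric\om+2\eps\om)$. The morphism $\nu$ is an isomorphism near a general fiber $W_z$ of $g$. Hence
$$2\pi c_1(K_{W_z})+[\beta]_{|W_z}=2\eps[\nu^*\om]_{|W_z},$$
which is a K\"ahler class. By Theorem~\ref{thm:paun}, the class $2\pi c_1(K_{W/Z})+[\beta]$ is pseudoeffective. If $g$ is birational, this is also clear directly, since $K_{W/Z}$ is then effective. The push-forward of this class to $X$ is
$$2\pi c_1(K_X)-\frac{2\pi}{m}c_1(N)+[\Ric\om]+2\eps[\om]=2\eps[\om]-\frac{2\pi}mc_1(N),$$
and it is again pseudoeffective. So there is a quasi-plurisubharmonic function $u$ with
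$$2\eps\om+\ddc u\ge\frac{2\pi}m[N].$$
In particular, $u$ is $\om$-psh and $\Delta_\om u\ge-2n\eps$, so that $\|\Delta_\om u\|\le4n\eps\le\eta'$. Corollary~\ref{cor:nopole}(2) now gives $N=0$.
\end{proof}

\begin{prop}\label{prop:base}
The manifold $Z$ is birational to a terminal projective variety $Y$ with $K_Y\equiv0$. Moreover, the induced map $X\map Y$ sends no prime divisor into a subset of codimension at least two.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:mmp}(2), the system $|mK_Z|$ is non-empty. If $\kappa(Z)>0$, this system has positive dimension, so some member $B$ passes through a point of $Z^\circ$. Then $g^*B$ meets $\nu^{-1}(X^\circ)$, which contradicts Lemma~\ref{lemma:base}. Thus $\kappa(Z)=0$. The model $Y$ given by Theorem~\ref{thm:mmp}(1) is terminal, and $K_Y\sim_{\mathbb Q}0$.

Let $V\subset Y$ be a closed subset of codimension at least two. Lemma~\ref{lemma:base} holds for every smooth projective model of the base. We may therefore assume that there is a birational morphism $\rho\colon Z\to Y$ such that $\rho^{-1}(V)$ is a divisor. This divisor is $\rho$-exceptional. Let $B\in|mK_Z|$. The effective divisor $\rho_*B$ is numerically trivial, hence zero. It follows that $mK_Y\sim0$ and that
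$$B=m\sum_Ea(E,Y)\,E,$$
where $E$ runs over the $\rho$-exceptional prime divisors and $a(E,Y)$ is the discrepancy. All these discrepancies are positive, because $Y$ is terminal. So the support of $B$ contains $\rho^{-1}(V)$. If a prime divisor on $X$ were mapped into $V$, its strict transform on $W$ would be a component of $g^*B$. This again contradicts Lemma~\ref{lemma:base}.
\end{proof}

\subsection{The \'etale cover}

\begin{proof}[Proof of Theorem B]
Let $Y$ be as in Proposition~\ref{prop:base}. By Theorem~\ref{thm:BB}, there is a quasi-\'etale cover
$$\gamma\colon Y'=A\times\prod_{i\in I}Y_i\times\prod_{j\in J}Z_j\longrightarrow Y$$
whose factors are of the required types. Discrepancies do not decrease under quasi-\'etale covers (\cite[Proposition 5.20]{KM98}). So $Y'$ is terminal, and hence so are its factors. This gives (2).

By purity of the branch locus, $\gamma$ is \'etale over the smooth locus $Y_{\mathrm{reg}}$. The singular locus of $Y$ has codimension at least two. By Proposition~\ref{prop:base}, there is thus an open set $U\subset X$, with complement of codimension at least two, on which $X\map Y$ is a morphism with values in $Y_{\mathrm{reg}}$. Then $U'=U\times_YY'\to U$ is a finite \'etale cover. Every component of $U'$ dominates $Y'$, and the general fiber of $U'\to Y'$ is irreducible, so $U'$ is connected. Since $X$ is smooth, we have $\pi_1(U)\cong\pi_1(X)$. Hence $U'\to U$ extends to a finite \'etale cover $X'\to X$.

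Let $f'\colon X'\map Y'$ be the induced map. Over a dense open subset of $Y'$, it is the base change by $\gamma$ of a smooth proper restriction of $f$. It is therefore almost holomorphic with rationally connected general fiber, which is (1). Finally, $X'\to X$ and $\gamma$ are finite, so (3) follows from Proposition~\ref{prop:base}.
\end{proof}

\section{Examples}\label{sec:examples}

We end with examples showing that the geometric assumptions in our results are needed.

\subsection{The assumptions of Theorem A}
Projective space shows that uniruled manifolds must be excluded. A curve of genus two, with its hyperbolic metric scaled up, shows that the diameter must be bounded. A non-abelian nilmanifold carries almost flat Riemannian metrics (\cite{Gro78}) but no Ricci-flat metric, so the K\"ahler condition matters as well. The next two examples concern the curvature assumptions. In both, $\nu\colon X\to Y$ is the blow-up of a point on a projective $K3$ surface, with exceptional curve $E$. The surface $X$ is not uniruled, it satisfies both (a) and (b), and $K_X\sim E$ is not numerically trivial.

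\begin{exmp}[The lower Ricci bound]
Fix a Ricci-flat K\"ahler form $\om_Y$ on $Y$. The gluing construction of Arezzo and Pacard \cite{AP06} gives, for small $t>0$, a K\"ahler metric of constant scalar curvature on $X$ in the class $\nu^*[\om_Y]-t\,c_1(E)$. The diameters of these metrics remain bounded, and their scalar curvatures tend to zero with $t$. Hence Theorem~A fails without the lower bound on the Ricci curvature.
\end{exmp}

\begin{exmp}[The average of the scalar curvature]
Take a K\"ahler form $\om_Y$ so large that $\nu^*[\om_Y]+2\pi c_1(X)$ is a K\"ahler class. Choose a smooth volume form $\Omega$ on $X$ with $\nu^*\om_Y-\ddc\log\Omega>0$, and fix a K\"ahler form $\om_X$. For $0<t\le1$, let $\om_t=\nu^*\om_Y+t\om_X+\ddc\phi_t$ solve $\om_t^2=e^{\phi_t}\Omega$. Then
$$\Ric\om_t=-\om_t+t\om_X+\nu^*\om_Y-\ddc\log\Omega\ge-\om_t ,$$
and the diameters are bounded by \cite{FGS20}. The volumes stay away from zero and $K_X\cdot[\om_t]=t\,E\cdot[\om_X]$, so $\int_XS_{\om_t}\,d\mu_{\om_t}\to0$. Thus the assumption on $S_\om^-$ cannot be weakened to the cohomological condition $\int_XS_\om\,d\mu_\om\ge-\eps$. The example also shows that a canonical divisor can have arbitrarily small volume while the Ricci and diameter bounds are kept.
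\end{exmp}

\subsection{The assumptions and the conclusion of Theorem B}

\begin{exmp}[Scalar curvature is not enough]
Let $C$ be a curve of genus two. A product metric on $\mathbb P^1\times C$ with a small round first factor has positive scalar curvature. The base of the maximal rationally connected fibration is $C$. So the assumptions on the metric in Theorem~A do not imply the conclusion of Theorem~B.
\end{exmp}

\begin{exmp}[The fibration need not be a product]
Let $L$ be a non-torsion line bundle of degree zero on an elliptic curve, and let $X=\mathbb P(\sO\oplus L)$. This surface is the quotient of $\mathbb C\times\mathbb P^1$ by a group $\mathbb Z^2$ acting by translations on the first factor and by rotations on the second. It therefore carries a K\"ahler metric with non-negative Ricci curvature. Every finite \'etale cover of $X$ has the form $\mathbb P(\sO\oplus L')$, where $L'$ is a non-torsion line bundle on an elliptic curve. None of these covers is a product.
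\end{exmp}

\end{document}
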